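# The Dispersion of Finite-State Channels and Markov Sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the normal approximation to the optimal code size for every indecomposable finite-state channel, including channels with deletions and insertions. We also prove it for lossy compression of finite hidden Markov sources, at every distortion where the rate-distortion function is positive and differentiable. The two analyses combine, through unequal error protection coding, to give the exact second-order performance of joint source-channel coding with memory. Nothing is assumed about the structure of the optimal input process or test channel.

## I. Introduction

The coding theorems of information theory extend well beyond memoryless models. An indecomposable finite-state channel has capacity

$$C=\lim_{n\to\infty}\frac1n\max I(\mathbf X;\mathbf Y)$$

[1], [2], and so does a channel with synchronization errors [3]. The rate-distortion function $R(D)$ of a Markov source is a similar limit [2].

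For memoryless models, the speed of approach to these limits is also known. At block length $n$ and error probability $\varepsilon$, the largest channel code satisfies [4], [5]

$$\log M_C(n,\varepsilon)\cong nC+\sqrt{nV_C}\,\Phi^{-1}(\varepsilon),\tag{1}$$

where $\Phi$ is the Gaussian cdf. The smallest source code with excess-distortion probability $\varepsilon$ satisfies [6], [7]

$$\log M_S(n,D,\varepsilon)\cong nR(D)-\sqrt{nV_S}\,\Phi^{-1}(\varepsilon).\tag{2}$$

Wang, Ingber and Kochman [8] showed that joint source-channel coding (JSCC) with $\rho$ channel uses per sample has dispersion

$$V_J=V_S+\rho V_C;\tag{3}$$

see also [9].

Do these laws survive memory? Expansion (1) is known for the Gilbert–Elliott channel [10], for channels whose state is known at both ends [11], and for conditionally additive Markov noise [12]. Expansion (2) is known for the Gauss–Markov source [13]. Lossless JSCC of a Markov source is treated in [14]. In these cases the optimal distributions are explicit. General multi-letter characterizations exist [15], [16], but they do not establish Gaussian behavior. To our knowledge, (1) has been open for general finite-state channels and for the binary deletion channel. Expansion (2) appears as a conjecture in the recent paper [17], even for the symmetric binary Markov chain under Hamming distortion.

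We prove (1) for all indecomposable finite-state channels, allowing deletions and insertions, and (2) for finite hidden Markov sources. We then obtain (3), together with the law that replaces it when the channel has more than one dispersion.

One cannot simply treat blocks of length $b$ as letters. This perturbs the mean information by about $(n/b)\log b$, so $b$ must exceed $\sqrt n$, and the memoryless theorems are not uniform over such large alphabets. Our main step shows that long blocks are needed only for the *mean*. The *fluctuation* is captured, to any accuracy, by blocks of fixed length.

This makes the approach of [8] available. There, words are sorted into polynomially many classes at a logarithmic cost. The converse is proved for a fixed type, and the direct part maps source codebooks of different rates into an unequal error protection (UEP) code. The dyadic decomposition by which we reach fixed blocks is borrowed from the study of the range of a random walk [18].

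Section II sets the notation. Sections III and IV treat channels and sources, and Section V treats JSCC. Section VI shows that the dispersion is positive for deletion channels and for channels with noisy outputs. The lemmas are proved in the appendices.

## II. Notations

Logarithms are natural, $[n]=\{1,\dots,n\}$, and $G$ is a standard Gaussian variable. The letter $K$ denotes constants that depend only on the model. We write $\Rightarrow$ for convergence in law, and $o_P$, $O_P$ for orders in probability.

**Channels.** A channel is a kernel $W(o,\sigma'|x,\sigma)$ with finite input alphabet $\mathcal X$ and a finite state set. On input $x$ in state $\sigma$, it emits a string $o$ of length at most $r$ over a finite alphabet $\mathcal Y$, possibly empty, and moves to $\sigma'$. It starts in a fixed state $\sigma_0$. The receiver sees only the concatenation $\mathbf Y$ of the emitted strings, whose law is $W_n(\cdot|\mathbf x)$.

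We assume the channel is *indecomposable* [2]: for some $n_0$ and each input word of length $n_0$, there is a final state that has positive probability from every initial state. Examples are intersymbol interference channels with finite output, the trapdoor channel, and the deletion channel.

For an input law $P$ on $\mathcal X^n$, let

$$\imath_P(\mathbf x;\mathbf y)=\log\frac{W_n(\mathbf y|\mathbf x)}{PW_n(\mathbf y)},\qquad V(P,W_n)=\mathbb E\,\mathrm{Var}[\imath_P(\mathbf X;\mathbf Y)|\mathbf X].$$

Let $C_n=\max_P I(P,W_n)$ and $C=\lim C_n/n$. The *deficiency* of $P$ is $C_n-I(P,W_n)$, and $\Pi_n$ is the set of laws with deficiency at most $n^{1/4}$. The largest code with average error probability at most $\varepsilon$ has size $M_C(n,\varepsilon)$.

**Sources.** The source $(S_j)$ is a letter-by-letter function of a stationary, irreducible, aperiodic finite Markov chain. The reproduction alphabet is finite, and $0\le d(s,\hat s)\le d_{\max}$ with $\min_{\hat s}d(s,\hat s)=0$. For words, $d$ denotes the *total* distortion, and $\mathcal B(\mathbf s,t)=\{\hat{\mathbf s}:d(\mathbf s,\hat{\mathbf s})\le t\}$. Let

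$$R_n(D)=\tfrac1n\min\{I(\mathbf S;\hat{\mathbf S}):\mathbb E\,d(\mathbf S,\hat{\mathbf S})\le nD\},\qquad R(D)=\lim R_n(D).$$

We call $D>0$ *regular* if $R(D)>0$ and $R$ is differentiable at $D$. We then put $\lambda=-R'(D)>0$. By convexity, all but countably many $D$ with $R(D)>0$ are regular. The smallest codebook that meets $\mathcal B(\mathbf S,nD)$ with probability at least $1-\varepsilon$ has size $M_S(n,D,\varepsilon)$.

For $\theta\ge0$, the *tilted information* is

$$J_{n,\theta}(\mathbf s)=-\log\sum_{\hat{\mathbf s}}Q_{n,\theta}(\hat{\mathbf s})e^{-\theta d(\mathbf s,\hat{\mathbf s})},$$

where the distribution $Q_{n,\theta}$ minimizes $F_n(\theta)=\mathbb EJ_{n,\theta}(\mathbf S)$. It is classical [19] that $F_n(\theta)=n\min_{D'}[R_n(D')+\theta D']$ and

$$\mathbb E\exp\{J_{n,\theta}(\mathbf S)-\theta d(\mathbf S,\hat{\mathbf s})\}\le1\quad\text{for all }\hat{\mathbf s}.\tag{4}$$

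We write $\zeta_{n,\theta}=J_{n,\theta}(\mathbf S)-F_n(\theta)$ and $\zeta_n=\zeta_{n,\lambda}$.

## III. The Dispersion of Finite-State Channel Coding

**Theorem 1 (Channel dispersion).** *For every indecomposable channel, the limits*

$$V_{\min}=\lim\frac1n\inf_{P\in\Pi_n}V(P,W_n),\qquad V_{\max}=\lim\frac1n\sup_{P\in\Pi_n}V(P,W_n),\tag{5}$$

*taken along powers of two, exist and are finite. For $0<\varepsilon<1$, as $n\to\infty$ through all integers,*

$$\log M_C(n,\varepsilon)=nC+\sqrt{nV_\varepsilon}\,\Phi^{-1}(\varepsilon)+o(\sqrt n),$$

*where $V_\varepsilon=V_{\min}$ for $\varepsilon\le\frac12$ and $V_\varepsilon=V_{\max}$ otherwise.*

*Remark 1.* Like the capacity, the dispersions are multi-letter limits. We do not obtain closed forms for them, or a rate for the $o(\sqrt n)$ term.

Define

$$\Psi(t)=\min_{V_{\min}\le v\le V_{\max}}\mathbb P[\sqrt v\,G\le t].$$

The minimum is attained at $V_{\min}$ for $t<0$ and at $V_{\max}$ for $t>0$. The function $\Psi$ is nondecreasing and continuous at every $t\neq0$. It is continuous everywhere if $V_{\min}>0$.

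**Lemma 2 (Information spectrum).** *The limits (5) exist and are finite. Moreover:*

*(a) For $v\in\{V_{\min},V_{\max}\}$ there are input laws $P_n$ under which $(\imath_{P_n}(\mathbf X;\mathbf Y)-nC)/\sqrt n\Rightarrow\sqrt v\,G$.*

*(b) For $t\ne0$ and $\delta>0$ there are output laws $Q_n$ with*

$$\liminf_{n\to\infty}\min_{\mathbf x}\mathbb P_{\mathbf x}\left[\log\frac{W_n(\mathbf Y|\mathbf x)}{Q_n(\mathbf Y)}\le nC+t\sqrt n\right]\ge\Psi(t)-\delta.$$

The proof is in Appendix A. In outline, for an input near capacity, the information density of a block is close in $L^1$ to the sum over its two halves. A crude fourth-moment bound turns this into an $L^2$ estimate that is summable over dyadic scales. The fluctuation therefore reduces to a sum over blocks of fixed length, whose law depends only on the block type of the codeword.

*Proof of Theorem 1.* Let $M=\lceil\exp\{nC+t\sqrt n\}\rceil$ with $t\ne0$, taking $t>0$ if $C=0$. Random coding with threshold decoding gives error probability at most

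$$\mathbb P[\imath_{P_n}\le\log M+\log n]+1/n.$$

For any output law $Q_n$, every code has error probability at least

$$\min_{\mathbf x}\mathbb P_{\mathbf x}[\log(W_n/Q_n)\le\log M-\log n]-1/n.$$

Both bounds are standard [5], [15]. By Lemma 2 and continuity of $\Psi$ at $t$, the optimal error probability tends to $\Psi(t)$. This limit is below $\varepsilon$ for $t<\sqrt{V_\varepsilon}\,\Phi^{-1}(\varepsilon)$ and above $\varepsilon$ for $t>\sqrt{V_\varepsilon}\,\Phi^{-1}(\varepsilon)$, which proves the theorem when $C>0$.

If $C=0$, then Lemma 2(a) and $\mathbb Ee^{-\imath_{P_n}}\le1$ force $V_{\max}=0$, and the lower bound $\log M_C\ge0$ suffices. ∎

## IV. The Dispersion of Lossy Coding of Markov Sources

**Theorem 3 (Source dispersion).** *Let $D$ be regular. Then $V_S=\lim\frac1n\mathrm{Var}[J_{n,\lambda}(\mathbf S)]$ exists and is finite, and for $0<\varepsilon<1$,*

$$\log M_S(n,D,\varepsilon)=nR(D)-\sqrt{nV_S}\,\Phi^{-1}(\varepsilon)+o(\sqrt n).$$

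The proof uses two lemmas, both proved in Appendix B.

**Lemma 4 (Tilted information).** *We have $F_n(\lambda)=nR(D)+n\lambda D+O(1)$. The limit $V_S$ exists and is finite, and $\zeta_n/\sqrt n\Rightarrow\sqrt{V_S}\,G$. If $\theta_n\to\lambda$, then $\|\zeta_{n,\theta_n}-\zeta_n\|_2=o(\sqrt n)$.*

*Remark 2.* The slopes of the convex functions $R_n$ at $D$ tend to $-\lambda$. By the last claim of the lemma, $V_S$ is therefore the limit of the per-letter dispersions of the memoryless sources whose letters are $n$-blocks. For the symmetric binary chain, [17] shows that this limit exists and is positive, and conjectures that it is the operational dispersion. Theorem 3 proves that conjecture.

**Lemma 5 (Covering).** *Let $D_n=D+O(n^{-1/2})$ and $\delta>0$. There are laws $\hat Q_n$ on reproduction words such that*

$$\limsup_{n\to\infty}\mathbb P\left[-\log\hat Q_n(\mathcal B(\mathbf S,nD_n))>nR(D_n)+\zeta_n+\delta\sqrt n\right]\le\delta.$$

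The difficulty here is that the distortion of an optimal test channel is not known to concentrate on the scale $\sqrt n$. We let the slope depend on the source word, which brings the distortion within $O(\sqrt n)$ of its target. A short final segment, coded at an adjustable rate, absorbs the rest.

*Proof of Theorem 3.* Draw $M$ codewords independently from $\hat Q_n$. A source word with $\hat Q_n(\mathcal B(\mathbf s,nD))\ge n/M$ is left uncovered with probability at most $e^{-n}$. Lemmas 4 and 5, with $\delta\downarrow0$, give achievability.

Conversely, sum (4) over any codebook of size $M$ and apply Markov's inequality, as in [7], [16]. This gives

$$\mathbb P[\mathbf S\text{ is covered},\ J_{n,\lambda}(\mathbf S)-\lambda nD>\log M+\log n]\le1/n.$$

Since $J_{n,\lambda}(\mathbf S)-\lambda nD=nR(D)+\zeta_n+O(1)$, Lemma 4 completes the proof. ∎

## V. JSCC Dispersion with Memory

A JSCC scheme maps $n$ source letters to $m$ channel inputs, and maps the channel output to a reproduction $\hat{\mathbf S}$. Let $\varepsilon^*(n,m,D)$ be the least possible value of $\mathbb P[d(\mathbf S,\hat{\mathbf S})>nD]$.

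**Theorem 6 (JSCC).** *Let $D$ be regular, $C>0$ and $V_S+V_{\min}>0$. Put $\rho=R(D)/C$. Suppose $D_n=D+O(n^{-1/2})$ and $m=m_n$ satisfy*

$$\frac{mC-nR(D_n)}{\sqrt n}\to L\in\mathbb R.$$

*Then*

$$\varepsilon^*(n,m,D_n)\to\mathbb E\,\Psi\!\left(\frac{\sqrt{V_S}\,G-L}{\sqrt\rho}\right).\tag{6}$$

*If $V_{\min}=V_{\max}=V_C$, this limit equals $\Phi\big(-L/\sqrt{V_S+\rho V_C}\big)$.*

*Remark 3.* When the two dispersions differ, the encoder uses a low-variance input for source words that fit below capacity and a high-variance input for the others. A law of the form (6) was found in [14] for lossless transmission.

*Proof.* Since $m/n\to\rho$, Lemma 4 gives

$$\Gamma_n:=\frac{nR(D_n)+\zeta_n-mC}{\sqrt m}\Rightarrow\Gamma:=\frac{\sqrt{V_S}\,G-L}{\sqrt\rho}.$$

By assumption, $\Psi$ is almost surely continuous at $\Gamma$. Fix $\delta>0$ and nonzero numbers $t_1<\dots<t_N$. Let $\Psi^+(t)=\Psi(t_i)$ for the least $t_i>t$, or $1$ if there is none. Let $\Psi^-(t)=\Psi(t_i)$ for the largest $t_i<t$, or $0$ if there is none.

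**Achievability.** We use the UEP construction of [8], with $\Gamma_n$ in place of the source type. Class $i$ has $M_i=\lceil\exp\{mC+t_i\sqrt m\}\rceil$ messages. Each message independently receives a reproduction word drawn from $\hat Q_n$ and a channel word drawn from $P^{(i)}$. Here $P^{(i)}$ is the length-$m$ law of Lemma 2(a) for the variance that attains $\Psi(t_i)$.

The encoder takes the least $i$ with $t_i>\Gamma_n+2\delta/\sqrt\rho$. It sends a message of that class whose reproduction lies in $\mathcal B(\mathbf S,nD_n)$. The decoder looks for a unique message, in any class $i'$, whose channel word satisfies $\imath_{P^{(i')}}>\log M_{i'}+\log n$.

We declare an error if no suitable class exists. Otherwise there are three ways to fail.

1. No reproduction in class $i$ is close enough. By Lemma 5, this has probability at most $\delta+o(1)$.
2. A wrong channel word passes its threshold. By Markov's inequality, each word of class $i'$ does so with probability at most $1/(nM_{i'})$. The total is at most $N/n$.
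3. The transmitted word misses its threshold. Given class $i$, this has probability $\Psi(t_i)+o(1)$.

Since $\Psi^+$ is upper semicontinuous,

$$\limsup\varepsilon^*\le\delta+\mathbb E\Psi^+(\Gamma+2\delta/\sqrt\rho).$$

**Converse.** Let $Q$ be the average of the $N$ output laws that Lemma 2(b) provides at length $m$ for $t_1,\dots,t_N$. For any scheme, (4) gives

$$\mathbb E\exp\left\{J_{n,\lambda}(\mathbf S)-\lambda d(\mathbf S,\hat{\mathbf S})-\log\frac{W_m(\mathbf Y|\mathbf X)}{Q(\mathbf Y)}\right\}\le1.$$

As in [9], the excess-distortion probability is therefore at least

$$\mathbb P\left[\log\frac{W_m(\mathbf Y|\mathbf X)}{Q(\mathbf Y)}\le J_{n,\lambda}(\mathbf S)-\lambda nD_n-\log n\right]-\frac1n.$$

The threshold inside equals $mC+\Gamma_n\sqrt m+o(\sqrt n)$. Condition on $\mathbf S$ and apply Lemma 2(b), which is uniform in the channel input. This gives $\liminf\varepsilon^*\ge\mathbb E\Psi^-(\Gamma-\delta)-\delta$.

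Refining and extending the grid while letting $\delta\downarrow0$ proves (6). ∎

## VI. Positive Dispersion and the Deletion Channel

We now show that the $\sqrt n$ term is really present in two broad classes of channels.

**Theorem 7.** *Let $C>0$.*

*(i) Suppose each input letter is independently skipped, with no output and no change of state, with probability $p\in(0,1)$. Then $V_{\min}\ge pC^2/(1-p)$.*

*(ii) Suppose each output string is a single letter and, for some $q\in(0,1)$ and some law $\nu$,*

$$W(y,\sigma'|x,\sigma)\ge q\,\nu(y)\sum_{y'}W(y',\sigma'|x,\sigma).$$

*Then $V_{\min}>0$.*

The binary deletion channel has positive capacity for $p<1$ [20]. For $0<p<1$ and $\varepsilon<\frac12$, its backoff $nC-\log M_C(n,\varepsilon)$ is thus asymptotic to a positive multiple of $\sqrt n$. We do not decide whether its two dispersions coincide.

*Proof.* Divide time into windows of length $h$, a power of two. In case (i), take $h=1$ and call a skipped letter a *blank* window. In case (ii), the channel can be realized so that each output is independently pure $\nu$-noise with probability $q$, without affecting the law of the state. Call a window blank if all its outputs are pure noise, and put $p=q^h$.

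Let $W'_n$ be the channel with blank probability $p+t$. It arises from $W_n$ by blanking each window additionally with probability $t/(1-p)$. We claim that

$$I(P,W'_n)\le nC-cnt+K\log n\tag{7}$$

for some $c>0$ and all $P$. To see this, reveal the additional blanks to the receiver, and let $N$ be their number.

In case (i), what remains is $W_{n-N}$. Then (9) of Appendix A gives (7) with $c=C/(1-p)$. This thinning argument is related to that of [21].

In case (ii), at most $N+1$ segments remain, of total length $n-hN$. By Remark 4, they carry at most $(n-hN)C+K(N+1)$ nats, with $K$ independent of $h$. Choosing $h>K/C$ gives (7).

Now let $P\in\Pi_n$, and let $\Lambda$ be the likelihood ratio of the blank pattern under $p+t$ against $p$. It is independent of $\mathbf X$. The variational lower bound on mutual information and the Cauchy–Schwarz inequality give

$$I(P,W'_n)\ge\mathbb E[\Lambda\,\imath_P]\ge I(P,W_n)-\sqrt{\mathrm{Var}[\Lambda]\,V(P,W_n)}.$$

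For $t=\tau/\sqrt n$, we have $\mathrm{Var}[\Lambda]\to\exp\{\tau^2/(hp(1-p))\}-1$. Compare with (7), let $n\to\infty$, and then let $\tau\downarrow0$. The result is $V_{\min}\ge hp(1-p)c^2$. ∎

## Appendix A: Proofs for Channel Dispersion

The inequalities (E1)–(E5) used below are collected in Appendix C.

### A. Cutting the channel

Let $Z_1,Z_2,\dots$ be independent. Each $Z_j$ contains an independent sample of $W(\cdot|x,\sigma)$ for every pair $(x,\sigma)$, and the channel uses the appropriate sample at time $j$.

For an interval $A$, let $Y_A$ be the output obtained by restarting in state $\sigma_0$ and using $(x_j,Z_j)_{j\in A}$. Then $Y_A\sim W_{|A|}(\cdot|\mathbf x_A)$ and $\mathbf Y=Y_{[n]}$. Given the input, disjoint intervals have independent outputs.

Let $\tau_j$ be the number of steps after time $j$ until the trajectories from all states have merged, or the block has ended. Uniformly in the input,

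$$\mathbb P[\tau_j>t]\le Ke^{-t/K}.\tag{8}$$

Indeed, take any $n_0$ steps and the corresponding common final state. With probability bounded below, at each step every state that can still reach this target moves to a state that can still reach it. All trajectories then merge.

**Lemma 8.** *Partition $[n]$ into intervals $A_1,\dots,A_k$. Put $\tilde{\mathbf Y}=(Y_{A_1},\dots,Y_{A_k})$ and $\omega=\sum_i\log(|A_i|+1)$. There are conditional prefix-code lengths $c(\mathbf Y|\tilde{\mathbf Y})$ and $c(\tilde{\mathbf Y}|\mathbf Y)$ with mean at most $K\omega$ for every input word. For every input law,*

$$\mathbb E|\imath(\mathbf X;\mathbf Y)-\imath(\mathbf X;\tilde{\mathbf Y})|\le K\omega.$$

*Consequently,*

$$I(\mathbf X;\mathbf Y)\le\sum_iI(\mathbf X_{A_i};Y_{A_i})+K\omega,\qquad|C_n-nC|\le K\log(n+1).\tag{9}$$

*Proof.* Let $A_i$ start at time $j+1$. The part of $\mathbf Y$ emitted during $A_i$ agrees with $Y_{A_i}$ after a prefix of length at most $r\tau_j$ is removed from each. To describe either output given the other, specify the segment lengths and these prefixes. By (8), the mean length is at most $K\omega$.

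Apply (E4) in both directions, once unconditionally and once given $\mathbf X$. This bounds the difference of the information densities.

Since $\tilde{\mathbf Y}$ is the output of a product channel, we obtain the first part of (9), and also $|C_n-\sum_iC_{|A_i|}|\le K\omega$. Taking many intervals of equal length gives the second part. ∎

*Remark 4.* If all output strings are single letters, the segment lengths need not be described. Then $\omega$ may be replaced by $k$, so $C_n\le nC+K$. The same proof shows that the true outputs on any $k$ disjoint intervals carry at most $C\sum_i|A_i|+Kk$ nats.

### B. Fourth moments

On strings of length at most $rn$, let $\mathrm{ed}$ be the insertion-deletion distance. A string has at most $N=(rn+1)(|\mathcal Y|+1)$ neighbors. With $\alpha=\log 2N$, it follows that $\sum_{\mathbf y}e^{-\alpha\,\mathrm{ed}(\mathbf y,\mathbf y')}\le2$. For an output law $Q$, define

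$$\bar Q(\mathbf y)=\max_{\mathbf y'}Q(\mathbf y')e^{-\alpha\,\mathrm{ed}(\mathbf y,\mathbf y')}.$$

Then $\bar Q\ge Q$, the total mass of $\bar Q$ is at most $2$, and $\log\bar Q$ is $\alpha$-Lipschitz.

**Lemma 9.** *Let $P$ be any input law, possibly a point mass, and $Q$ any output law. If $U$ is $\imath_P(\mathbf X;\mathbf Y)$ or $\log(W_n(\mathbf Y|\mathbf X)/\bar Q(\mathbf Y))$, then*

$$\|U-\mathbb E[U|\mathbf X]\|_4\le K\sqrt n\log(n+1).$$

*Proof.* Resample $Z_j$ to obtain $\mathbf Y'$. Then $\mathrm{ed}(\mathbf Y,\mathbf Y')\le2r(1+\tau_j)$, so $\log\bar Q$ changes by at most $K\log(n+1)$ in $L^4$.

The outputs $\mathbf Y$ and $\mathbf Y'$ have the same law, both unconditionally and given $\mathbf X$. Hence (E4), with $c=\alpha\,\mathrm{ed}+\log2$, gives the same bound for the changes in $\log PW_n$ and in $\log W_n(\cdot|\mathbf X)$. Now apply (E3). ∎

### C. Reduction to types

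Let $Q_a^*$ be the capacity-achieving output law of $W_a$, so that $D(W_a(\cdot|\mathbf x)\|Q_a^*)\le C_a$ for every $\mathbf x$. For an interval $A$ of length $a$, put

$$\jmath_A=\log\frac{W_a(Y_A|\mathbf X_A)}{\bar Q_a^*(Y_A)},\qquad\xi_A=\jmath_A-\mathbb E[\jmath_A|\mathbf X].$$

These functions do not depend on the input law, and $\mathbb E[\jmath_A|\mathbf X]\le C_a$. For a law $T$ on $\mathcal X^a$, let $v_a(T)=\mathbb E_T\,\xi_{[a]}^2/a$. This is linear in $T$. When $a$ divides the block length, let $\Xi_a$ be the sum of $\xi_A$ over the consecutive intervals of length $a$.

**Lemma 10.** *Let $b<\ell$ be powers of two, with $b$ sufficiently large and $\ell$ dividing $n$. Let $P$ have deficiency at most $n\ell^{-3/4}$. Then*

$$\|\Xi_\ell-\Xi_b\|_2\le K\sqrt n\,b^{-1/13}.\tag{10}$$

*The average $\bar P$ of the marginals of $P$ on the consecutive $b$-blocks lies in $\Pi_b$. Finally, for every $T\in\Pi_b$,*

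$$\left|\sqrt{v_b(T)}-\sqrt{V(T,W_b)/b}\right|\le Kb^{-1/13}.\tag{11}$$

*Proof.* Let $\Delta_A$ be the deficiency of the law of $\mathbf X_A$. The variable $U=\jmath_A-\imath(\mathbf X_A;Y_A)$ satisfies $\mathbb Ee^{-U}\le2$ and $\mathbb EU\le\Delta_A$. By (E1),

$$\mathbb E|\jmath_A-\imath(\mathbf X_A;Y_A)|\le\Delta_A+4.\tag{12}$$

Let $A$ have length $a$ and halves $A',A''$. The variable

$$U=\jmath_{A'}+\jmath_{A''}-\imath(\mathbf X_A;Y_{A'},Y_{A''})$$

satisfies $\mathbb Ee^{-U}\le4$. By Lemma 8, it also satisfies $\mathbb EU\le\Delta_A+K\log a$. Set $e_A=\xi_A-\xi_{A'}-\xi_{A''}$. Centering at most doubles an $L^1$ norm, so (E1), (12) and Lemma 8 give

$$\mathbb E|e_A|\le K(\Delta_A+\log a).$$

Lemma 9 and (E2) then give

$$\mathbb Ee_A^2\le K(\Delta_A+1)^{2/3}a^{2/3}\log^2a.$$

Now let $a$ be a power of two with $b\le a\le\ell$. By (9), the average of $\Delta_A$ over the $n/a$ intervals of length $a$ is at most

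$$a\ell^{-3/4}+K\log a\le Ka^{1/4}.\tag{13}$$

Given $\mathbf X$, the $e_A$ of these intervals are independent and centered. Jensen's inequality therefore yields

$$\|\Xi_a-\Xi_{a/2}\|_2^2\le Kn\,a^{-1/6}\log^2a.$$

Summing the square roots over $a=2b,4b,\dots,\ell$ proves (10).

By (13) and concavity of mutual information, the deficiency of $\bar P$ is at most $2^{-3/4}b^{1/4}+K\log b$. This is at most $b^{1/4}$ for large $b$.

For $T\in\Pi_b$, combine (12), Lemma 9 and (E2). The squared $L^2$ distance between $\xi_{[b]}$ and $\imath_T-\mathbb E[\imath_T|\mathbf X]$ is at most $Kb^{5/6}\log^2b$. This gives (11). ∎

### D. Proof of Lemma 2

**The limits.** Let $s_b^-$ and $s_b^+$ be the minimum and maximum of $\sqrt{v_b}$ on $\Pi_b$. Apply Lemma 10 with $n=\ell$ and $P\in\Pi_\ell$. Since $\|\Xi_\ell\|_2^2=\ell v_\ell(P)$ and $\|\Xi_b\|_2^2=\ell v_b(\bar P)$,

$$s_b^--Kb^{-1/13}\le s_\ell^-\le s_\ell^+\le s_b^++Kb^{-1/13}.$$

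Let $\ell\to\infty$ and then $b\to\infty$. Both sequences converge to finite limits. By (11), these limits are $\sqrt{V_{\min}}$ and $\sqrt{V_{\max}}$.

**Part (a).** Let $\ell$ be the largest power of two not exceeding $n^{3/4}$, and let $k=\lfloor n/\ell\rfloor$. Choose $T_\ell\in\Pi_\ell$ with $v_\ell(T_\ell)\to v$. Use $k$ independent blocks of law $T_\ell$, followed by an independent capacity-achieving input on the remaining interval.

On each interval, $C_{|A|}-\mathbb E[\jmath_A|\mathbf X]$ is nonnegative, and by (12) its mean is at most $2\Delta_A+4$. Together with (12) and Lemma 8, this gives

$$\mathbb E\Big|\imath(\mathbf X;\mathbf Y)-nC-\sum_A\xi_A\Big|\le Kk\ell^{1/4}=o(\sqrt n).$$

By Lemma 9, the remaining interval contributes $o_P(\sqrt n)$. The other $k$ terms are i.i.d. with total variance $nv+o(n)$. Their fourth moments satisfy $k\,\mathbb E\xi_A^4/n^2\le K(\log n)^4/k\to0$. Lyapunov's theorem proves (a).

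**Part (b).** Now let $\ell$ be the largest power of two not exceeding $n^{0.55}$. Put $k=\lfloor n/\ell\rfloor$ and $n'=k\ell$, and form $\Xi_\ell$ and $\Xi_b$ on $[n']$. Choose a nonzero $t'<t$ with $\Psi(t')>\Psi(t)-\delta$, and define the exceptional set

$$\mathcal E_n=\{\mathbf x:\mathbb P_{\mathbf x}[\Xi_\ell\le t'\sqrt n]<\Psi(t)-\delta\}.$$

We claim that, for large $n$, every law supported on $\mathcal E_n$ has deficiency greater than $n^{0.55}$.

Suppose this fails along a subsequence. Fix a large power of two $b$, and condition on the type $T$ of the $n'/b$ consecutive $b$-blocks of the input. There are polynomially many types, so conditioning lowers the mutual information by $O(\log n)$. Hence some law supported on a single type class inside $\mathcal E_n$ has deficiency at most $n^{0.55}+O(\log n)$.

By (9), its marginal on $[n']$ obeys a bound of the same form. That bound is below $n'\ell^{-3/4}$ for large $n$. Lemma 10 therefore gives (10) and $T\in\Pi_b$.

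For every word of type $T$, the sum $\Xi_b$ has the same law. Its terms are independent, centered and bounded, with total variance $n'v_b(T)$. The central limit theorem and Chebyshev's inequality give, for any $\eta>0$,

$$\liminf\mathbb P[\Xi_\ell\le t'\sqrt n]\ge\inf_{s_b^-\le s\le s_b^+}\mathbb P[sG<t'-\eta]-Kb^{-2/13}\eta^{-2}.$$

For small $\eta$ and then large $b$, the right side exceeds $\Psi(t)-\delta$. This contradicts the definition of $\mathcal E_n$ and proves the claim.

If $\mathcal E_n$ is nonempty, let $Q'$ be the capacity-achieving output law of $W_n$ restricted to $\mathcal E_n$. Otherwise choose $Q'$ arbitrarily. For every $\mathbf x\in\mathcal E_n$, the claim gives

$$\mathbb E_{\mathbf x}\log(W_n/\bar Q')\le C_n-n^{0.55}.$$

By Lemma 9, $\log(W_n/\bar Q')\le nC+t'\sqrt n$ with probability tending to one, uniformly on $\mathcal E_n$.

For the other words, partition $[n]$ into the $k$ blocks and the remainder, and define the sub-probability

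$$Q''(\mathbf y)=\sum_{\tilde{\mathbf y}}e^{-c(\mathbf y|\tilde{\mathbf y})}\prod_A\tfrac12\bar Q^*_{|A|}(y_A).$$

Keep only the term $\tilde{\mathbf y}=\tilde{\mathbf Y}$, and apply (E4) given $\mathbf x$ to compare $W_n(\mathbf Y|\mathbf x)$ with the likelihood of $\tilde{\mathbf Y}$. Uniformly in $\mathbf x$,

$$\log\frac{W_n(\mathbf Y|\mathbf x)}{Q''(\mathbf Y)}\le\sum_A\jmath_A+O_P(k\log n)\le nC+\Xi_\ell+o_P(\sqrt n).$$

Any probability law $Q_n\ge(\bar Q'+Q'')/3$ now satisfies (b). ∎

## Appendix B: Proofs for Source Dispersion

Constants in this appendix are uniform for $\theta$ in a bounded set.

### A. Proof of Lemma 4

Partition $[n]$ into $k$ intervals. An interval depends on the past only through one hidden state, so $\sum_iH(\mathbf S_{A_i})-H(\mathbf S)\le Kk$. Every test channel therefore satisfies

$$I(\mathbf S;\hat{\mathbf S})\ge\sum_iI(\mathbf S_{A_i};\hat{\mathbf S}_{A_i})-Kk.$$

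Product test channels give subadditivity in the other direction. Thus $0\le\sum_iF_{|A_i|}-F_n\le Kk$. Taking many equal intervals, and using convexity for $R_n$, we obtain the familiar bounds

$$0\le n(R_n-R)\le K,\qquad0\le F_n-nF\le K,\tag{14}$$

where $F(\theta)=\min_{D'}[R(D')+\theta D']$. This proves the first claim.

Generate the hidden chain by independent random maps $Z_j$, as in Appendix A, and include in each $Z_j$ an independent stationary state. Let $\tilde{\mathbf S}_A$ be the source restarted from that state at the beginning of $A$, with $\mathbf S=\tilde{\mathbf S}_{[n]}$. Disjoint intervals give independent words. By (8), $\tilde{\mathbf S}_A$ differs from $\mathbf S_A$ in at most $K$ places on average.

Put $\zeta_A=J_{|A|,\theta}(\tilde{\mathbf S}_A)-F_{|A|}(\theta)$. The function $J_{n,\theta}$ is $\theta d_{\max}$-Lipschitz in Hamming distance. Hence (8) and (E3) give $\|\zeta_A\|_4\le K\sqrt{|A|}$.

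Let $U=\sum_iJ_{|A_i|,\theta}(\mathbf S_{A_i})-J_{n,\theta}(\mathbf S)$. Averaging (4) over a product law gives $\mathbb Ee^{-U}\le1$, and we have seen that $\mathbb EU\le Kk$. By (E1) and the Lipschitz property,

$$\mathbb E\Big|\zeta_{[n]}-\sum_i\zeta_{A_i}\Big|\le Kk.\tag{15}$$

First split $[n]$ according to the binary expansion of $n$. By (15) and (E2), the $L^2$ error is $O((n\log n)^{1/3})$. Next fix a power of two $b$. Discard the pieces shorter than $b$, and halve the others repeatedly down to length $b$.

Halving an interval of length $a$ causes a centered error with second moment at most $Ka^{2/3}$. Errors at the same scale are independent, so together they have $L^2$ norm at most $K\sqrt n\,a^{-1/6}$. Summing over scales gives

$$\Big\|\zeta_{n,\theta}-\sum_{A}\zeta_A\Big\|_2\le K\sqrt n\,b^{-1/6}+o(\sqrt n),\tag{16}$$

where the sum is over the $\lfloor n/b\rfloor$ consecutive $b$-blocks. Its terms are bounded and i.i.d. Letting $n\to\infty$ and then $b\to\infty$ proves both convergence of the variance and the central limit theorem.

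For fixed $b$, strict concavity of the logarithm makes $J_{b,\theta}(\mathbf s)$ unique on the support of the source. By compactness, it is continuous in $\theta$ there. Applying (16) at $\theta_n$ and at $\lambda$ proves the last claim. ∎

### B. Proof of Lemma 5

Fix a small $\eta>0$ and a large constant $\kappa$. Put

$$\ell=\lceil\kappa\sqrt n\rceil,\qquad k=\lfloor(n-n^{0.6})/\ell\rfloor,\qquad n'=k\ell,\qquad u=n-n'\sim n^{0.6}.$$

**Choosing the slope.** The function $g(\theta)=n'[F(\theta)-\theta D-R(D)]$ is concave and nonpositive. Since $D$ is regular, it vanishes only at $\lambda$. For large $n$ there are thus $\lambda^-<\lambda<\lambda^+$, both tending to $\lambda$, with $g(\lambda^\pm)=-\eta\sqrt n$.

Let $\Theta$ consist of the five points $\lambda$, $\lambda^\pm$ and $(\lambda+\lambda^\pm)/2$. Put $Q=\frac15\sum_{\theta\in\Theta}Q_{\ell,\theta}$, and define

$$\Lambda(\theta)=-\log\sum_{\hat{\mathbf s}}Q^{\otimes k}(\hat{\mathbf s})e^{-\theta d(\mathbf S_{[n']},\hat{\mathbf s})},\qquad f(\theta)=\Lambda(\theta)-\theta n'D-n'R(D)-\zeta_n.$$

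For $\theta\in\Theta$, let $U=\Lambda(\theta)-J_{n',\theta}(\mathbf S_{[n']})$. Then $\mathbb Ee^{-U}\le1$ by (4), and $\mathbb EU\le Kk$ by (14). Combining (E1), (15) and Lemma 4,

$$\mathbb E|f(\theta)-g(\theta)|\le K\sqrt n/\kappa+o(\sqrt n).$$

Choose $\kappa$ so that, for large $n$, we have $|f-g|\le\eta\sqrt n/3$ on $\Theta$ with probability at least $1-\eta$. We work on this event.

The function $f$ is smooth and concave, and $f(\lambda^\pm)<f(\lambda)$. It therefore has a maximizer $\theta^*\in(\lambda^-,\lambda^+)$. Suppose $\theta^*\ge\lambda$; the other case is symmetric. Reflecting $\theta^*$ about the midpoint of $[\lambda,\lambda^+]$ and using concavity,

$$f(\theta^*)\le2f\!\left(\tfrac{\lambda+\lambda^+}2\right)-\min\{f(\lambda),f(\lambda^+)\}\le2\eta\sqrt n.$$

**The main segment.** Tilt $Q^{\otimes k}$ by $e^{-\theta^*d(\mathbf S_{[n']},\cdot)}$. The $k$ block distortions remain independent and lie in $[0,w]$, where $w=\ell d_{\max}$. Their sum has mean $n'D$, because $f'(\theta^*)=0$. By (E5), the sum is within $w$ of $n'D$ with tilted probability at least $(k+1)^{-3}$.

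Let $\mathcal G$ be the set of multiples $z$ of $\eta\sqrt n$ with $|z|\le w+\eta\sqrt n$. Its size is bounded in $n$. For some $z\in\mathcal G$, the sum lies in $(n'D+z-\eta\sqrt n,\ n'D+z]$ with tilted probability at least $(k+1)^{-3}/|\mathcal G|$. Undoing the tilt and using $\theta^*\to\lambda$,

$$-\log Q^{\otimes k}(\mathcal B(\mathbf S_{[n']},n'D+z))\le n'R(D)+\zeta_n-\lambda z+(2+\lambda)\eta\sqrt n+o(\sqrt n).\tag{17}$$

**The final segment.** Fix $z\in\mathcal G$. The distortion budget left for the last $u$ letters, denoted $\mathbf S'$, is $uD+y$, where $y=n(D_n-D)-z=O(\sqrt n)$. Put $D'=D+(y-n^{0.45})/u$, so that $D'\to D$.

Cut this segment into blocks of length $a=\lceil n^{0.2}\rceil$, reproducing any leftover letters by a constant. Replace the blocks by their independent restarted versions, and call the result $\tilde{\mathbf S}$. This changes $O_P(n^{0.4})$ letters. Apply the test channel attaining $R_a(D')$ to each block, and let $Q_z$ be the resulting reproduction law.

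The distortion and the information density of each block have variance $O(a^2)$. Their totals thus have standard deviation $O(n^{0.4})$. By (14), with probability tending to one they are at most

$$t_0=uD'+n^{0.44}\quad\text{and}\quad r_0=uR(D')+n^{0.44},$$

respectively. Given $\tilde{\mathbf S}$, this event has probability at most $e^{r_0}Q_z(\mathcal B(\tilde{\mathbf S},t_0))$. So $Q_z(\mathcal B(\tilde{\mathbf S},t_0))\ge e^{-r_0}/2$ with probability tending to one. Returning to $\mathbf S'$ and using differentiability of $R$, with probability tending to one,

$$-\log Q_z(\mathcal B(\mathbf S',uD+y))\le uR(D)-\lambda y+o(\sqrt n).\tag{18}$$

Since $|\mathcal G|$ is bounded, (18) holds for all $z\in\mathcal G$ simultaneously.

Take $\hat Q_n=Q^{\otimes k}\times|\mathcal G|^{-1}\sum_zQ_z$. When (17) and (18) are added, $z$ cancels. The sum is

$$nR(D_n)+\zeta_n+(2+\lambda)\eta\sqrt n+o(\sqrt n).$$

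Choosing $\eta<\delta/(2+\lambda)$ proves the lemma. ∎

## Appendix C: Elementary Probability Inequalities

**(E1)** *If $\mathbb Ee^{-U}\le c$, then $\mathbb E|U|\le\mathbb EU+2c$.*

This follows from $|U|\le U+2e^{-U}$.

**(E2)** $\mathbb EU^2\le(\mathbb E|U|)^{2/3}(\mathbb EU^4)^{1/3}$.

This is Hölder's inequality.

**(E3)** *Let $U$ be a function of independent variables $\mathbf X,Z_1,\dots,Z_n$. If resampling any one $Z_j$ changes $U$ by at most $\beta$ in $L^4$, then $\|U-\mathbb E[U|\mathbf X]\|_4\le K\beta\sqrt n$.*

Each Doob martingale difference $M_j$ is a conditional expectation of such a change, so $\|M_j\|_4\le\beta$. Burkholder's inequality gives $\|\sum_jM_j\|_4^2\le K\sum_j\|M_j\|_4^2$.

**(E4)** *Let $U,V$ be discrete, and let $c\ge0$ satisfy $\sum_ue^{-c(u|v)}\le1$ for all $v$. Then, for $p=1$ and $p=4$,*

$$\left\|\left(\log\frac{P_V(V)}{P_U(U)}\right)^+\right\|_p\le\|c(U|V)\|_p+K.$$

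The function $q(u)=\sum_vP_V(v)e^{-c(u|v)}$ is a sub-probability, so $\mathbb E[q(U)/P_U(U)]\le1$. Hence $\log(P_V(V)/P_U(U))-c(U|V)$ exceeds $t$ with probability at most $e^{-t}$. This is a form of Barron's lemma [22].

**(E5)** *If $T$ is a sum of $k$ independent variables in $[0,w]$, then $\mathbb P[|T-\mathbb ET|\le w]\ge(k+1)^{-3}$.*

Let $T'$ be an independent copy of $T$. By Markov's inequality, applied to $T$ and to $kw-T'$, each of the events $T\le\mathbb ET+w$ and $T'\ge\mathbb ET-w$ has probability at least $1/(k+1)$. When both occur, replace the summands of $T$ by those of $T'$ one at a time. One of the $k+1$ resulting sums is within $w$ of $\mathbb ET$. Each has the law of $T$, so the union bound proves the claim.

## References

[1] D. Blackwell, L. Breiman and A. J. Thomasian, "Proof of Shannon's transmission theorem for finite-state indecomposable channels," *Ann. Math. Statist.*, 1958.

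[2] R. G. Gallager, *Information Theory and Reliable Communication*. Wiley, 1968.

[3] R. L. Dobrushin, "Shannon's theorems for channels with synchronization errors," *Probl. Inf. Transm.*, 1967.

[4] V. Strassen, "Asymptotische Abschätzungen in Shannons Informationstheorie," *Trans. Third Prague Conf. Inf. Theory*, 1962.

[5] Y. Polyanskiy, H. V. Poor and S. Verdú, "Channel coding rate in the finite blocklength regime," *IEEE Trans. Inf. Theory*, 2010.

[6] A. Ingber and Y. Kochman, "The dispersion of lossy source coding," *Proc. Data Compression Conf.*, 2011.

[7] V. Kostina and S. Verdú, "Fixed-length lossy compression in the finite blocklength regime," arXiv:1102.3944.

[8] D. Wang, A. Ingber and Y. Kochman, "The dispersion of joint source-channel coding," arXiv:1109.6310.

[9] V. Kostina and S. Verdú, "Lossy joint source-channel coding in the finite blocklength regime," arXiv:1209.1317.

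[10] Y. Polyanskiy, H. V. Poor and S. Verdú, "Dispersion of the Gilbert–Elliott channel," *IEEE Trans. Inf. Theory*, 2011.

[11] M. Tomamichel and V. Y. F. Tan, "Second-order coding rates for channels with state," *IEEE Trans. Inf. Theory*, 2014.

[12] M. Hayashi and S. Watanabe, "Finite-length analyses for source and channel coding on Markov chains," *Entropy*, 2020.

[13] P. Tian and V. Kostina, "The dispersion of the Gauss–Markov source," *IEEE Trans. Inf. Theory*, 2019.

[14] R. Yaguchi and M. Hayashi, "Second order analysis for joint source-channel coding with general channel and Markovian source," *IEEE Trans. Inf. Theory*, 2019.

[15] M. Hayashi, "Information spectrum approach to second-order coding rate in channel coding," *IEEE Trans. Inf. Theory*, 2009.

[16] I. Kontoyiannis and J. Zhang, "Arbitrary source models and Bayesian codebooks in rate-distortion theory," *IEEE Trans. Inf. Theory*, 2002.

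[17] B. Krishnamachari, "A block hierarchy for rate-distortion and dispersion of binary Markov sources," arXiv:2603.07435.

[18] J.-F. Le Gall, "Propriétés d'intersection des marches aléatoires I," *Comm. Math. Phys.*, 1986.

[19] I. Csiszár, "On an extremum problem of information theory," *Studia Sci. Math. Hungar.*, 1974.

[20] M. Mitzenmacher and E. Drinea, "A simple lower bound for the capacity of the deletion channel," *IEEE Trans. Inf. Theory*, 2006.

[21] M. Rahmati and T. M. Duman, "Upper bounds on the capacity of deletion channels using channel fragmentation," *IEEE Trans. Inf. Theory*, 2015.

[22] A. R. Barron, *Logically Smooth Density Estimation*, Ph.D. thesis, Stanford University, 1985.
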